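\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[unicode]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\sub}{\subseteq}
\newcommand{\ovl}{\overline}
\newcommand{\ab}{\mathrm{ab}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
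\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Abelianisation of the congruence kernel]{The congruence kernel of every higher rank arithmetic group has finite abelianisation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Congruence subgroup problem, anisotropic groups, bounded generation, transfer, Ihara's lemma}
\subjclass[2020]{20H05 (primary), 19B37, 20G30 and 11F75 (secondary)}

\begin{document}

\begin{abstract}
Serre conjectured that the congruence kernel of an $S$-arithmetic group of higher rank is finite. We prove that its abelianisation is finite, for all absolutely almost simple simply connected groups over number fields. The result is unconditional and covers all anisotropic groups. When the Margulis--Platonov conjecture holds, as it does for norm one groups of division algebras, we identify the largest prosolvable quotient of the congruence kernel with the dual of the metaplectic kernel. In that case the prosolvable completions of congruence subgroups are boundedly generated.
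\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the congruence subgroup problem for arithmetic groups of higher rank, above all for those that contain no unipotent elements.

Let $G$ be an absolutely almost simple simply connected group over a number field $K$, and let $S$ be a finite set of places containing the archimedean ones. The congruence kernel $C=C^S(G)$ is the profinite group that measures the difference between $S$-arithmetic and $S$-congruence subgroups of $G(K)$. Put $\rk_SG=\sum_{v\in S}\rk_{K_v}G$. Serre's conjecture \cite{Serre} predicts that $C$ is finite if $\rk_SG\ge2$ and $G$ is isotropic at the non-archimedean places of $S$.

For $\SL_n$, $n\ge3$, this is the theorem of Bass, Milnor and Serre \cite{BMS}, whose proof rests on stability for the functor $K_1$. The conjecture is known for all $K$-isotropic groups, see \cite{Rag1}, \cite{Rag2}, and for many anisotropic ones, by the work of Kneser, Rapinchuk and Tomanov; see the survey \cite{PRsurvey}. These proofs need either unipotent elements or a good supply of semisimple subgroups. They leave out the groups $\SL_1(B)$, where $B$ is a division algebra, as well as many anisotropic groups of types ${}^2A_n$, ${}^{3,6}D_4$ and $E_6$.

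For a long time the main hope for a uniform solution was {\it bounded generation}. It holds for arithmetic Chevalley groups of rank at least two, see \cite{CK}, \cite{Tavgen}, and, together with the Margulis--Platonov conjecture, it implies that $C$ is finite, see \cite{Lubotzky}, \cite{PlRapBG}. This implication is among the reasons for studying bounded generation and its weaker forms, such as the bounded reduction of \cite{Gvoz}. However, by \cite{CRRZ} an infinite $S$-arithmetic subgroup of an anisotropic group is never boundedly generated. Width with respect to conjugacy classes was proposed as a substitute in \cite{AM}, where it is estimated for certain orthogonal groups.

Here we settle the abelian part of Serre's conjecture for all groups at once. Our method uses neither factorisations nor the classification of forms. For a topological group $H$, we write $H'$ for the closure of its commutator subgroup, and $H^{\ab}=H/H'$. Our main theorem reads as follows.

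\begin{thm}\label{main}
Let $G$ be an absolutely almost simple simply connected group over a number field $K$, and let $\rk_SG\ge2$. Then $C^{\ab}$ is finite. Moreover, every term of the closed derived series of $C$ is open in $C$.

Consequently, for every $n$ there is a constant $c_n=c_n(G,S)$ with the following property. If $\Gamma$ is an $S$-congruence subgroup, and $\Gamma/\Delta$ is a finite solvable quotient of derived length at most $n$, then $\Delta$ has index at most $c_n$ in an $S$-congruence subgroup.
\end{thm}

The rank condition cannot be dropped, since the Betti numbers of modular curves are unbounded.

To make the answer exact, one has to know the normal subgroups of $G(K)$. Let $\mathcal A$ be the finite set of non-archimedean places at which $G$ is anisotropic. The Margulis--Platonov conjecture (MP) says that every non-central normal subgroup of $G(K)$ is the preimage of an open normal subgroup of $G_{\mathcal A}=\prod_{v\in\mathcal A}G(K_v)$. It is a theorem for most groups, see \cite{PRsurvey}, and in particular for all groups $\SL_1(B)$, see \cite{Segev}, \cite{SegevSeitz}. Let $M(S,G)$ denote the metaplectic kernel, a finite group computed in \cite{PRmeta}.

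\begin{thm}\label{solvable}
In the setting of Theorem~\ref{main}, assume that {\rm(MP)} holds for $G$ and that $S\cap\mathcal A=\varnothing$. Then $C''=C'$, and $C^{\ab}$ is dual to $M(S,G)$. In particular, one can take $c_n=|M(S,G)|$ for all $n$.
\end{thm}

\begin{cor}\label{corollary}
\leavevmode
\begin{enumerate}
\item[(a)] Under the assumptions of Theorem~\ref{solvable}, the prosolvable completion of every $S$-congruence subgroup is a product of finitely many procyclic subgroups.
\item[(b)] Let $G=\SL_1(B)$ for a central division algebra $B$. Assume that $\rk_SG\ge2$, that $S\cap\mathcal A=\varnothing$, and that $S$ contains a non-archimedean place or a real place splitting $B$. Then the kernel of any homomorphism from an $S$-congruence subgroup to a finite solvable group is an $S$-congruence subgroup.
\item[(c)] {\rm(Ihara's lemma.)} Let $B$ be a quaternion algebra that is split at some archimedean place and at a non-archimedean place $v$. Let $S$ consist of $v$ and the archimedean places. In an $S$-congruence subgroup of $\SL_1(B)$, let $\Gamma_1$, $\Gamma_2$ be the stabilisers of two adjacent vertices of the tree of $\SL_2(K_v)$. If two homomorphisms from $\Gamma_1$ and $\Gamma_2$ to a finite solvable group agree on $\Gamma_1\cap\Gamma_2$, then their kernels are congruence subgroups.
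\end{enumerate}
\end{cor}

Thus bounded generation, which fails for the anisotropic groups themselves, holds for their prosolvable completions. Versions of (c) for Shimura curves were proved under additional hypotheses in \cite{DT} and \cite{MS}. For compact hyperbolic $3$-manifolds, Ihara's lemma is derived in \cite{CV} from an assumed case of the congruence subgroup property.

We do not prove Serre's conjecture in full. Under (MP), what remains is to show that the topologically perfect group $C'$ has no non-abelian finite simple quotients.

The idea of the proof is the following. A Hecke operator at a place $u$ sends a character $\ph$ of $\Gamma$ to another character. The value of the latter at $\gamma$ is a sum over the cycles of $\gamma$ on a sphere in the building at $u$. In higher rank we can arrange that $\gamma$ commutes with an independent element $\eps\in\Gamma$. For a suitable $u$, this element collects the non-trivial cycles into packets whose sizes are divisible by the order of $\ph$. Then only the fixed points contribute, and their contribution depends on the position of $u$ in a class group of the centraliser of $\gamma$. This position can be prescribed independently for two elements with the same image in $\Gamma^{\ab}$. Comparing them, we obtain a polynomial identity for the action of $G(K_v)$ on $C^{\ab}$.

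The cycle decomposition is the one behind the norm relations for Heegner points, see \cite{Gross}, and the auxiliary place is chosen in the spirit of Thaine \cite{Thaine}. Units in tori were already used by Serre \cite{Serre}. The construction of generic tori, and the device of approximating an element of $C$ by regular elements with prescribed local centralisers, come from Prasad and Rapinchuk \cite{PRgeneric}, \cite{PRkernel}.

Section~\ref{Prelim} fixes notation and collects the facts we need. Section~\ref{Transfer} introduces the Hecke operators. In Section~\ref{Reduction} we reduce Theorem~\ref{main} to three propositions, which are proved in Sections~\ref{GenericSection}, \ref{PlaceSection} and~\ref{CycleSection}. Section~\ref{SolvableSection} contains the proofs of Theorem~\ref{solvable} and Corollary~\ref{corollary}.

\section{Preliminaries and notation}\label{Prelim}

\subsection*{Groups and tori}

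Throughout, $G$, $K$ and $S$ are as in Theorem~\ref{main}. Our reference for the arithmetic of algebraic groups is \cite{PlRap}. For a non-archimedean place $v$, we write $\Oo_v$ for the valuation ring of $K_v$ and $k_v$ for its residue field. We fix a semisimple model of $G$ outside a finite set of places. The letter $\A$ stands for the ring of adeles with the components in $S$ omitted.

Let $\Phi$ be the absolute root system, $W$ its Weyl group, and $f=|\Aut\Phi|$. Let $\Phi_l$ be the set of long roots; in the simply laced case $\Phi_l=\Phi$. For $\alpha\in\Phi_l$ put
\begin{equation}\label{defP}
P(Z)=\sum_{\beta\in\Phi_l}\bigl(Z^{\langle\alpha,\beta^\vee\rangle}-1\bigr)\in\Z[Z,Z^{-1}].
\end{equation}
This does not depend on $\alpha$. The exponents lie between $-2$ and $2$, and the extreme ones occur only for $\beta=\pm\alpha$. Hence $Z^2P(Z)$ is a monic polynomial of degree $4$ with constant term~$1$.

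A {\it regular} element always means a regular semisimple one; its centraliser is a maximal torus. Let $K_0$ be the smallest extension of $K$ over which $G$ is an inner form. The splitting field $K_T$ of a maximal $K$-torus $T$ contains $K_0$. The action on roots embeds $\Gal(K_T/K)$ in $\Aut\Phi$ and $\Gal(K_T/K_0)$ in $W$. We call $T$ {\it generic} over a finite extension $F/K_0$ if $\Gal(FK_T/F)=W$.

Let $L/K$ be a finite Galois extension splitting $T$. For a cocharacter $\nu$ of $T$ and an idele $x$ of $L$, we write $\nu[x]$ for the image of $N_{L/K}(\nu(x))$ in $T(\A)$. This symbol is a homomorphism in each variable, it lies in $T(K)$ for $x\in L^*$, and
\begin{equation}\label{normtwist}
\nu[\theta x]=(\theta^{-1}\nu)[x]\quad\text{for }\theta\in\Gal(L/K).
\end{equation}

\subsection*{Completions}

Let $\hat G$ be the completion of $G(K)$ with respect to its $S$-arithmetic subgroups. By strong approximation, we have an exact sequence
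$$
1\to C\to\hat G\xrightarrow{\ \pi\ }G(\A)\to1,
$$
in which $\pi$ is open. An $S$-congruence subgroup is the intersection of $G(K)$ with a compact open subgroup of $G(\A)$. Since $\rk_SG\ge2$, every $S$-arithmetic subgroup has finite abelianisation, by Margulis' normal subgroup theorem \cite{Margulis}. Therefore, so does every compact open subgroup of $\hat G$.

We fix an open subgroup $C_1$ of $C$ that is normal in $\hat G$, and set
$$
\tilde G=\hat G/C_1,\qquad D=C/C_1,\qquad d=|D|,\qquad \Pi=\Hom_{\mathrm{cont}}(C_1,\Q/\Z).
$$
The projection $\tilde G\to G(\A)$ is again denoted by $\pi$. The group $\tilde G$ acts on $\Pi$ by $(g\ph)(c)=\ph(g^{-1}cg)$, with open stabilisers. Our aim is to show that $\Pi$ is finite. On a first reading one may take $C_1=C$, so that $\tilde G=G(\A)$, and take the map $s$ below to be the identity.

We call a compact open subgroup $\Omega\le\tilde G$ {\it small} if it centralises $D$, meets $D$ trivially, and its image in $G(\A)$ is a product $\prod_{v\notin S}\Omega_v$. We identify a small subgroup with its image, and we write $\hat\Omega$ for its preimage in $\hat G$. Small subgroups form a base of neighbourhoods of $1$.

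Every $\ph\in\Pi$ extends to a continuous character of $\hat\Omega$ for some small $\Omega$. Indeed, start with any small $\Omega_0$, and take an open normal subgroup $O$ of $\hat\Omega_0$ with $O\cap C_1\le\ker\ph$. Then $\ph$ extends to $C_1O$, trivially on $O$.

\begin{lem}\label{power}
There are $b\ge1$ and a continuous map $s\colon G(\A)\to\tilde G$ such that $s(\pi(g))=g^b$ for all $g\in\tilde G$. It satisfies $gs(x)g^{-1}=s(\pi(g)x\pi(g)^{-1})$, and its restriction to any commutative subgroup is a homomorphism.
\end{lem}

\begin{proof}
The centraliser $H$ of $D$ in $\tilde G$ is a normal subgroup of some finite index $j$, and $D\cap H$ is central in $H$. Put $b=2dj$. If $\pi(g)=\pi(h)$, then $g^j,h^j\in H$ differ by an element of $D\cap H$, so $g^b=h^b$. Thus $s$ is well defined. It is equivariant by construction, and continuous because $\pi$ is open. If $\pi(g)$ and $\pi(h)$ commute, then $[h^j,g^j]\in D\cap H$ and $(gh)^j\in g^jh^j(D\cap H)$. Hence $(gh)^b=g^bh^b[h^j,g^j]^{d(2d-1)}=g^bh^b$.
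\end{proof}

\begin{lem}\label{admissible}
For every small $\Omega$ the group of invariants $\Pi^\Omega$ is finite.
\end{lem}

\begin{proof}
There is an exact sequence $H^1(\hat\Omega,\Q/\Z)\to\Pi^\Omega\to H^2(\Omega,\Q/\Z)$, whose first term is finite. By the K\"unneth formula, it suffices to check that the groups $H^i(\Omega_v,\Q/\Z)$, $i=1,2$, are finite for all $v$ and zero for almost all $v$. Let $p$ be the residue characteristic of $v$.

The group $\Omega_v$ is a compact $p$-adic Lie group with semisimple Lie algebra. By Lazard's theory \cite{Lazard} and Whitehead's lemmas, $H_1(\Omega_v,\Z_p)$ and $H_2(\Omega_v,\Z_p)$ are finitely generated torsion modules. The prime-to-$p$ part of the cohomology comes from a finite quotient. This gives finiteness.

Now let $p$ be large. Then $\Omega_v=G(\Oo_v)$, and $G(k_v)$ is perfect and has trivial Schur multiplier \cite{Steinberg}. So it remains to show that $H^i(\Omega_v,\F_p)=0$ for $i=1,2$. The first congruence subgroup is uniform. Its cohomology with coefficients in $\F_p$ is therefore the exterior algebra on the $\F_p$-dual $\g^*$ of $\operatorname{Lie}G(k_v)$, see \cite{Lazard}. Over $\ovl\F_p$, the $G(k_v)$-module $\g^*$ is a sum of pairwise non-isomorphic Frobenius twists of the adjoint module. Each of them is irreducible and carries an invariant symmetric form. Hence $\g^*$ and $\bigwedge^2\g^*$ have no invariants. Finally, $H^1(G(k_v),\g^*)=0$ by \cite[Theorem~E]{Nori}, which says that $H^1(H,\F_p^n)=0$ for any subgroup $H\le\mathrm{GL}_n(\F_p)$ acting semisimply, once $p$ is large in terms of $n$. The Hochschild--Serre spectral sequence finishes the proof.
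\end{proof}

\subsection*{Kummer theory}

Let $L$ be a number field containing exactly $w_L$ roots of unity, and let $U\le L^*$ be a free abelian subgroup of finite rank. Fix a compatible system of roots of unity. The action on the roots of the elements of $U$ gives a homomorphism
$$
\varkappa\colon\Gal(\ovl L/L(\mu_\infty))\to\Hom(U,\hat\Z).
$$
It is classical that its image $I$ is open, see for example \cite{Ribet}.

\begin{lem}\label{Kummer}
We have $\varkappa(\Gal(\ovl L/L^{\ab}))\supseteq w_LI$.
\end{lem}

\begin{proof}
Let $\chi$ be the cyclotomic character of $L$. For $\rho\in\Gal(\ovl L/L)$, and $\sigma$ in the domain of $\varkappa$, we have $\varkappa(\rho\sigma\rho^{-1}\sigma^{-1})=(\chi(\rho)-1)\varkappa(\sigma)$. The elements $\chi(\rho)-1$ generate the closed ideal $w_L\hat\Z$.
\end{proof}

\section{Transfer and Hecke spheres}\label{Transfer}

In this section $\Omega$ is a small subgroup, $\ph\colon\hat\Omega\to\Q/\Z$ is a continuous character, and $\Gamma=G(K)\cap\hat\Omega$.

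The group $\hat G$ acts on the discrete set $X=\hat G/\hat\Omega=\tilde G/\Omega$. Choose a representative $h_y\in\hat G$ for each $y\in X$. If $g\in\hat G$ fixes $y$, put $\ph^y(g)=\ph(h_y^{-1}gh_y)$. This does not depend on the representative, and
\begin{equation}\label{conj}
\ph^{hy}(hgh^{-1})=\ph^y(g)\quad\text{for all }h\in\hat G.
\end{equation}
An element $c\in C_1$ fixes every point, and $\ph^{a\Omega}(c)=(a\ph)(c)$ for $a\in\tilde G$.

Let $Y\sub X$ be a finite $\Omega$-stable set. The {\it transfer} of $\ph$ along $Y$ is
$$
\ph_Y(g)=\sum_{y\in Y}\ph(h_{gy}^{-1}gh_y),\qquad g\in\hat\Omega.
$$
It is a continuous character of $\hat\Omega$, independent of the representatives. Choosing them along the cycles of $g$, we obtain the usual formula
\begin{equation}\label{cycles}
\ph_Y(g)=\sum_{i}\ph^{y_i}(g^{k_i}).
\end{equation}
Here we take one point $y_i$ from each cycle of $g$ on $Y$, and $k_i$ is the length of that cycle.

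\begin{defn}
A place $u\notin S$ is {\it good} if $G$ is split semisimple over $\Oo_u$, $\Omega_u=G(\Oo_u)$, and the residue characteristic does not divide $d$. For such a place, with a uniformiser $\varpi$, the {\it Hecke sphere} is
$$
Y_u=\Omega\, s(\alpha^\vee(\varpi))\,\Omega/\Omega\sub X,
$$
where $\alpha$ is a long root of a split maximal $\Oo_u$-torus $T$.
\end{defn}

All such pairs $(T,\alpha)$ are conjugate under $G(\Oo_u)$. So $Y_u$ does not depend on the pair, by Lemma~\ref{power}.

\begin{lem}\label{injective}
The natural map $Y_u\to G(K_u)/G(\Oo_u)$ is injective.
\end{lem}

\begin{proof}
Put $a=s(\alpha^\vee(\varpi))$. The stabiliser in $\Omega$ of the image of $a\Omega$ is $H=H_u\times\prod_{v\ne u}\Omega_v$, where $H_u=G(\Oo_u)\cap\pi(a)G(\Oo_u)\pi(a)^{-1}$. We must show that $H$ fixes $a\Omega$. We have $a^{-1}Ha\le D\times\Omega$, and projection to $D$ gives a continuous homomorphism $H\to D$. It is trivial on $\prod_{v\ne u}\Omega_v$ and on $T(\Oo_u)$, since these groups commute with $a$ by Lemma~\ref{power}. It is also trivial on pro-$p$ subgroups, where $p$ is the residue characteristic. The reduction of $H_u$ is a parabolic subgroup of $G(k_u)$ containing $T(k_u)$. Hence $H_u$ is generated by $T(\Oo_u)$ and pro-$p$ subgroups, and the homomorphism is trivial.
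\end{proof}

Let $\gamma\in\Gamma$ be regular with centraliser $T$. For $t\in T(\A)$, the image of $\gamma$ in $\tilde G$ commutes with $s(t)$, so $\gamma$ fixes $s(t)\Omega$. Put
$$
F_\gamma(t)=\ph^{s(t)\Omega}(\gamma).
$$

\begin{lem}\label{classfunction}
The value $F_\gamma(t)$ depends only on the class of $t$ modulo $T(K)\,(T(\A)\cap\Omega)$.
\end{lem}

\begin{proof}
For $r\in T(K)$ and $\omega\in T(\A)\cap\Omega$ we have $s(rt\omega)\Omega=r^bs(t)\Omega$. Since $r$ commutes with $\gamma$ in $G(K)$, the claim follows from \eqref{conj}.
\end{proof}

\section{Reduction of Theorem \ref{main} to Propositions \ref{Generic}, \ref{Place} and \ref{Cycles}}\label{Reduction}

The heart of the paper is the following identity, in which $P$ is the Laurent polynomial \eqref{defP}.

\begin{thm}\label{Identity}
Let $v\notin S$. Every neighbourhood of $1$ in $G(K_v)$ contains a semisimple element $t$ of infinite order such that $P(s(t)^j)\,\Pi=0$ for all $j\in\Z$.
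\end{thm}

Let us first see how it implies the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Fix a small $\Omega$. For each $v\notin S$, of residue characteristic $p$, take $t$ as in Theorem~\ref{Identity} inside an open pro-$p$ subgroup of $\Omega_v$. Put $\tau_v=s(t)=t^b\in\Omega_v$.

Suppose that a non-zero power of $\tau_v$ acts trivially on a $\tilde G$-submodule of $\Pi$. Let $N\unlhd\tilde G$ be the kernel of the action on this submodule. Then $N\cap\Omega_v$ is an infinite closed normal subgroup of $\Omega_v$. It is open, because the Lie algebra of $\Omega_v$ is simple over $\Q_p$. If $v\notin\mathcal A$, then $G(K_v)$ has no proper non-central normal subgroups \cite[\S7.2]{PlRap}. In that case $\Omega_v\le ND$, so $N\cap\Omega_v$ has index at most $d$ in $\Omega_v$. Thus $N$ contains the intersection $\Omega_v^\circ$ of all open subgroups of index at most $d$. This intersection is open, and it equals $\Omega_v$ for almost all $v$.

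\smallskip
{\bf Step 1.} For every $e\ge1$ the $e$-torsion subgroup $\Pi[e]$ is finite.
\smallskip

The element $\tau_v$ acts on $\Pi[e]$ through the finite ring $(\Z/e)[Z,Z^{-1}]/(P)$, so some power of it acts trivially. By the above, an open subgroup of $\Omega$ fixes $\Pi[e]$, and Lemma~\ref{admissible} applies. Since $e$ is arbitrary, we also see that $\Omega_v^\circ$ fixes the whole of $\Pi$ for $v\notin\mathcal A$.

\smallskip
{\bf Step 2.} For $v\in\mathcal A\setminus S$, a non-zero power of $\tau=\tau_v$ fixes $\Pi$.
\smallskip

Let $\ell\ne p$ be a prime. The element $\tau$ acts on $\Pi[\ell]$ with $p$-power order, hence semisimply. If $\zeta$ is an eigenvalue, then all powers of $\zeta$ are roots of $P$, so $\zeta$ has order at most $4$. Thus $\tau^{12}$ fixes $\Pi[\ell]$. Its order on $\Pi[\ell^k]$ is then a power of both $\ell$ and $p$. So $\tau^{12}$ fixes the prime-to-$p$ part of $\Pi$.

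By Step~1, the Pontryagin dual $V$ of the $p$-part of $\Pi$ is a finitely generated $\Z_p$-module. The action of $\Omega_v$ on $V\otimes\Q_p$ is continuous, hence analytic. The Lie algebra of $\Omega_v$ is semisimple, and $\log\tau$ is a semisimple element of it. So $\tau$ acts semisimply on $V\otimes\Q_p$, and the same argument shows that $\tau^{12}$ acts there trivially. The automorphisms of $V$ that are trivial on $V\otimes\Q_p$ form a finite group, and the claim follows.

\smallskip
Since $\mathcal A$ is finite, the two steps show that an open subgroup of $\Omega$ fixes $\Pi$. By Lemma~\ref{admissible}, $\Pi$ is finite, that is, $C_1'$ is open in $C_1$. The subgroup $C_1'$ is again normal in $\hat G$. Starting with $C_1=C$, we conclude by induction that every term $C^{(n)}$ of the derived series is open.

Finally, let $\Gamma$ and $\Delta$ be as in the theorem, and let $\hat\Delta$ be the closure of $\Delta$ in $\hat G$. The closure of $\Gamma$ contains $C$, so $\hat\Delta\ge C^{(n)}$. Hence the index of $\Delta$ in the $S$-congruence subgroup $G(K)\cap\hat\Delta C$ is at most $[C:C^{(n)}]$.
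\end{proof}

The proof of Theorem~\ref{Identity} splits into three propositions. To state them we need one more notion.

\begin{defn}
Let $T$ be a maximal $K$-torus, $\gamma,\eps\in T(K)$, and $e\ge1$. A place $u$ is {\it $e$-adapted} to $(\gamma,\eps)$ if the following conditions hold:
\begin{itemize}
\item $T$ extends to a split maximal torus of $G$ over $\Oo_u$, and $\gamma,\eps\in T(\Oo_u)$;
\item for every root $\beta$ of $T$, the index of $\langle\beta(\gamma)\rangle$ in $\langle\beta(\gamma),\beta(\eps)\rangle$, computed in $k_u^*$, is divisible by $e$.
\end{itemize}
\end{defn}

\begin{prop}\label{Generic}
Let $F/K_0$ be a finite extension. Every non-empty open subset of $\hat G$ contains a regular element $\gamma\in G(K)$ of infinite order, whose centraliser $T$ is generic over $F$, and such that the $S$-arithmetic subgroups of $T(K)$ have rank at least $2$.
\end{prop}

\begin{prop}\label{Place}
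There is an integer $n_0\ge1$, depending only on $K$ and $G$, with the following property. Let $T_1$ be generic over $K_0$, let $T_2$ be generic over $K_{T_1}$, and put $L=K_{T_1}K_{T_2}$. For $i=1,2$, let $\gamma_i,\eps_i\in T_i(K)$ generate a free abelian group of rank $2$. Let $e\ge1$, let $x$ be an idele of $L$ with $N_{L/K}(x)=1$, and let $\mathcal N\supseteq L^*$ be an open subgroup of finite index in the idele group of $L$.

Then there are infinitely many places $\q$ of $L$ such that:
\begin{enumerate}
\item the place $u$ below $\q$ splits completely in $L$;
\item $u$ is $e$-adapted to both pairs $(\gamma_i,\eps_i)$;
\item the uniformisers of $L_\q$, viewed as ideles, lie in $x^{n_0}\mathcal N$.
\end{enumerate}
\end{prop}

\begin{prop}\label{Cycles}
In the notation of Section~\ref{Transfer}, let $e\ph=0$. Let $\gamma\in\Gamma$ be regular with centraliser $T$, and let $\eps\in\Gamma\cap T(K)$. If a good place $u$ is $e$-adapted to $(\gamma,\eps)$, then
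$$
\ph_{Y_u}(\gamma)=\sum_{\beta\in\Phi_l}F_\gamma(\beta^\vee(\varpi)).
$$
\end{prop}

\begin{proof}[Proof of Theorem~\ref{Identity}]
Let $E$ be the compositum of all extensions of $K_v$ of degree at most $f$. It is a finite Galois extension that splits all maximal $K_v$-tori of $G$. Fix such a torus $T_v$ and a long root $\alpha$ of it. For $\eta\in E^*$ put
$$
t=N_{E/K_v}(\alpha^\vee(\eta))^{n_0}\in T_v(K_v).
$$
The homomorphism $\eta\mapsto t$ has non-zero differential, since the trace form of $E/K_v$ is non-degenerate. So $t$ can be made of infinite order and arbitrarily close to $1$. The powers of $t$ have the same form. It is therefore enough to prove that $P(s(t))\Pi=0$ for every $\eta$.

Take $\ph\in\Pi$ and $c\in C_1$. Extend $\ph$ to $\hat\Omega$ for a small $\Omega$, let $e$ be the order of the extension, and put $\Gamma=G(K)\cap\hat\Omega$. Set $y_j=s(t)^j\Omega\in X$ for $|j|\le2$. We have to show that
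\begin{equation}\label{goal}
\sum_{\beta\in\Phi_l}\ph^{y_{\langle\alpha,\beta^\vee\rangle}}(c)=|\Phi_l|\,\ph(c).
\end{equation}

\smallskip
{\bf Step 1.} Approximate $c$ by two elements with independent centralisers.
\smallskip

The subgroup $\hat\Omega'$ is open. Choose an open neighbourhood $\mathcal V\sub c\,\hat\Omega'$ of $c$ whose elements fix the five points $y_j$, and on which the functions $\ph^{y_j}$ are constant. Choose an open neighbourhood $\mathcal B$ of $1$ in $G(K_v)$ such that $s(gtg^{-1})^j\Omega=y_j$ for $g\in\mathcal B$ and $|j|\le2$.

By Proposition~\ref{Generic}, take $\gamma_1\in\mathcal V$ with centraliser $T_1$ generic over $K_0$. The $\mathcal B$-conjugates of the regular elements of $T_v(K_v)$ form an open subset of $G(K_v)$ with $1$ in its closure. As $\pi(\mathcal V)$ is a neighbourhood of $1$, the elements of $\mathcal V$ whose $v$-component lies in this subset form a non-empty open set. Apply Proposition~\ref{Generic} to it. We obtain $\gamma_2\in\mathcal V$ whose centraliser $T_2$ is generic over $K_{T_1}$ and equals $gT_vg^{-1}$ over $K_v$, for some $g\in\mathcal B$.

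Conjugating $T_v$, $\alpha$ and $t$ by $g$ does not change the points $y_j$. So we may assume that $T_2=T_v$ over $K_v$. By the last assertion of Proposition~\ref{Generic}, there are $\eps_i\in\Gamma\cap T_i(K)$ with $\langle\gamma_i,\eps_i\rangle\cong\Z^2$.

\smallskip
{\bf Step 2.} Find an idele that is trivial for $T_1$ and produces $t$ in $T_2$.
\smallskip

Put $L=K_{T_1}K_{T_2}$, and fix a $K$-embedding $L\to E$. It determines a place $\p$ of $L$ above $v$, and lets us regard $\alpha$ as a root of $T_2$ over $L$. Let $z$ be the idele with component $N_{E/L_\p}(\eta)$ at $\p$ and $1$ elsewhere. Then $\alpha^\vee[z]^{n_0}=t$.

Some $\theta\in\Gal(L/K_{T_1})$ acts on the cocharacters of $T_2$ as the reflection in $\alpha$. Put $x=z/\theta z$, so that $N_{L/K}(x)=1$. By \eqref{normtwist} we have $\nu[x]=(\nu-\theta^{-1}\nu)[z]$. Therefore
\begin{equation}\label{twovalues}
\beta^\vee[x^{n_0}]=\begin{cases}
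1&\text{for a root $\beta$ of }T_1,\\
t^{\langle\alpha,\beta^\vee\rangle}&\text{for a root $\beta$ of }T_2.
\end{cases}
\end{equation}

\smallskip
{\bf Step 3.} Compare the values of one Hecke operator at $\gamma_1$ and $\gamma_2$.
\smallskip

Let $\mathcal N$ be the group of ideles $a$ of $L$ such that $\nu[a]\in T_i(K)(T_i(\A)\cap\Omega)$ for $i=1,2$ and all cocharacters $\nu$ of $T_i$. It is open and contains $L^*$ and the archimedean components, so it has finite index. Take $\q$ and $u$ from Proposition~\ref{Place}. Discarding finitely many places, we may assume that $u$ is good.

Let $\varpi$ be a uniformiser of $K_u=L_\q$, and let $\varpi_\q$ be the corresponding idele of $L$. Under the embedding $L\to K_u$ we have $\beta^\vee(\varpi)=\beta^\vee[\varpi_\q]$. Thus Proposition~\ref{Cycles} and Lemma~\ref{classfunction} give
$$
\ph_{Y_u}(\gamma_i)=\sum_{\beta\in\Phi_l}F_{\gamma_i}(\beta^\vee[x^{n_0}]),\qquad i=1,2.
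$$
By \eqref{twovalues} and the choice of $\mathcal V$, this is the right-hand side of \eqref{goal} for $i=1$, and the left-hand side for $i=2$. But $\ph_{Y_u}$ is a continuous character of $\hat\Omega$, and $\gamma_1$, $\gamma_2$ lie in the same coset of $\hat\Omega'$. So the two values coincide.
\end{proof}

\begin{rem}
The last step rests on the fact that the transfer of a character is again a character. We know no substitute for this when $\ph$ takes values in a non-abelian simple group. This is what separates Theorem~\ref{solvable} from Serre's conjecture.
\end{rem}

\section{Obtaining generic elements}\label{GenericSection}

This section is devoted to Proposition~\ref{Generic}. The first step follows \cite{PRgeneric}. Let $\mathcal V\sub\hat G$ be the given open set.

\smallskip
{\bf Step 1.} Shrink $\mathcal V$ so that all its rational elements are regular with generic centraliser.
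\smallskip

The set $\pi(\mathcal V)$ contains a product of local open sets, almost all of which are $G(\Oo_u)$. For each $\sigma\in W$, choose a separate place $u$ of this kind that splits completely in $F$, and at which the model of $G$ is split. Fix an embedding $\ovl K\to\ovl{K_u}$. There is a maximal $\Oo_u$-torus on which Frobenius acts as $\sigma$. The regular elements of $G(\Oo_u)$ whose centralisers are $G(K_u)$-conjugate to this torus form a non-empty open set. Impose these finitely many conditions on the elements of $\mathcal V$. The resulting set is still open and non-empty.

If $\gamma\in G(K)$ lies in it and has centraliser $T$, then the subgroup $\Gal(FK_T/F)\le W$ meets every conjugacy class. By Jordan's lemma it equals $W$.

\smallskip
{\bf Step 2.} Make the centraliser as split as possible at the places of $S$.
\smallskip

The set $\mathcal V$ contains a coset $g\Delta$, where $g\in G(K)$ and $\Delta$ is $S$-arithmetic. Let $H$ be the product of the groups $G(K_v)$ over those $v\in S$ at which $G$ is isotropic. Then $\Delta$ is a lattice in $H$. By strong approximation, each factor of $H$ acts ergodically on $H/\Delta$.

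In each factor choose a maximal split torus and an element $a_v$ in the interior of a Weyl chamber of it. Put $a=(a_v)$. By the Howe--Moore theorem \cite{HM}, the action of $a$ on $H/\Delta$ is mixing. Hence, for any neighbourhood $\mathcal B$ of $1$ in $H$ and all large $n$, there is an element
$$
\gamma\in g\Delta\cap\mathcal Ba^n\mathcal B.
$$

On the space of minimal parabolic $K_v$-subgroups, $a_v$ and $a_v^{-1}$ have attracting fixed points, and these two subgroups are opposite. Let $\mathcal B$ be small and $n$ large. Then $\gamma$ maps a small compact neighbourhood of the first point into itself as a contraction, and $\gamma^{-1}$ does the same near the second point. So $\gamma$ has infinite order and normalises two opposite minimal parabolic $K_v$-subgroups. It therefore lies in their common Levi subgroup, and commutes with a maximal $K_v$-split torus.

Thus $\rk_{K_v}T=\rk_{K_v}G$ for all $v\in S$. A generic torus is $K$-anisotropic. By Dirichlet's theorem for tori \cite[\S5.4]{PlRap}, the $S$-arithmetic subgroups of $T(K)$ have rank
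$$
\sum_{v\in S}\rk_{K_v}T-\rk_KT=\rk_SG\ge2.
$$
This proves Proposition~\ref{Generic}.

\section{Obtaining an auxiliary place}\label{PlaceSection}

Here we prove Proposition~\ref{Place}. Let $n_0$ be the least common multiple of the finitely many $n$ for which $\Gal(K(\mu_n)/K)$ has exponent dividing $f$. The group $\Gal(L/K)$ embeds in $(\Aut\Phi)^2$, so $w_L$ divides $n_0$. Let $X_i$ be the character lattice of $T_i$.

\begin{lem}\label{independent}
The homomorphism
$$
X_1^2\oplus X_2^2\to L^*,\qquad(\xi_1,\xi_1',\xi_2,\xi_2')\mapsto\xi_1(\gamma_1)\,\xi_1'(\eps_1)\,\xi_2(\gamma_2)\,\xi_2'(\eps_2),
$$
is injective.
\end{lem}

\begin{proof}
The elements $\gamma_i$, $\eps_i$ are $K$-rational, so the map is equivariant under $\Gal(L/K_0)=W\times W$. The modules $X_1\otimes\Q$ and $X_2\otimes\Q$ are absolutely irreducible and non-isomorphic. Hence a non-zero kernel would contain $\{(j\xi,k\xi)\colon\xi\in X_i\}$ for some $i$ and some integers $(j,k)\ne(0,0)$. This means that $\gamma_i^j\eps_i^k=1$, contrary to the assumption.
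\end{proof}

Let $U\le L^*$ be the image of this homomorphism, and let $\varkappa$ and $I$ be as in Lemma~\ref{Kummer}. By Lemma~\ref{independent}, there is a homomorphism $\lambda\colon U\to\Z$ such that
$$
\lambda(\beta(\gamma_i))=0\quad\text{and}\quad\lambda(\beta(\eps_i))\ne0
$$
for $i=1,2$ and all roots $\beta$ of $T_i$. Since $I$ is open, we may replace $\lambda$ by a multiple and assume that $\lambda\in w_LI$. Let $m\ge1$ be divisible by all the numbers $e\,\lambda(\beta(\eps_i))$. Then the order of each $\lambda(\beta(\eps_i))$ in $\Z/m$ is divisible by $e$.

Lift the Artin symbol of $x$ to an element $\sigma_0\in\Gal(\ovl L/L)$. As $N_{L/K}(x)=1$, this element fixes $K^{\ab}$, and hence all roots of unity. We have $\varkappa(\sigma_0^{n_0})\in n_0I\sub w_LI$. So Lemma~\ref{Kummer} provides an element
$$
\sigma\in\sigma_0^{n_0}\Gal(\ovl L/L^{\ab})\quad\text{with}\quad\varkappa(\sigma)=\lambda.
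$$

Let $L_1$ be the compositum of $L(\mu_m,U^{1/m})$ and the class field of $\mathcal N$. By Chebotarev's theorem, there are infinitely many places $\q$ of $L$, of degree one over $K$, whose Frobenius class in $\Gal(L_1/L)$ contains the image of $\sigma$. We discard finitely many of them. Then the place $u$ below $\q$ splits completely in $L$, the tori $T_i$ extend to split maximal tori over $\Oo_u$, and $\gamma_i,\eps_i\in T_i(\Oo_u)$.

On $L^{\ab}$ the element $\sigma$ is the Artin symbol of $x^{n_0}$. This gives property (3). Further, $\sigma$ fixes $\mu_m$, so the group $k_u^*/k_u^{*m}$ is cyclic of order $m$. The power residue symbol identifies it with $\Z/m$ in such a way that the class of $a\in U$ is $\lambda(a)$. In this quotient $\beta(\gamma_i)$ is trivial, while $\beta(\eps_i)$ has order divisible by $e$. Hence $u$ is $e$-adapted to both pairs, and Proposition~\ref{Place} is proved.

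\section{Eliminating the non-trivial cycles}\label{CycleSection}

We turn to Proposition~\ref{Cycles}. The starting point is a description of stabilisers.

\begin{lem}\label{stabiliser}
Let $T$ be a split maximal $\Oo_u$-torus of $G$. Let $y\in G(K_u)/G(\Oo_u)$ be a coset that does not meet $T(K_u)$. Then there is a root $\beta$ such that every $r\in T(\Oo_u)$ fixing $y$ satisfies $\beta(r)=1$ in $k_u$.
\end{lem}

\begin{proof}
By the Iwasawa decomposition, $y=anG(\Oo_u)$, where $a\in T(K_u)$ and $n=\prod_{\beta>0}x_\beta(c_\beta)$ is a product of root elements ordered by height. Not all $c_\beta$ are integral. Multiply $n$ on the right by integral root elements, clearing one height after another for as long as possible. We arrive at a root $\beta$ such that $c_\beta\notin\Oo_u$ and all coordinates of smaller height are zero. If $r$ fixes $y$, then $n^{-1}rnr^{-1}\in G(\Oo_u)$. The $\beta$-coordinate of this element is $(\beta(r)-1)c_\beta$. So $\beta(r)-1$ is not a unit.
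\end{proof}

Let $\gamma$, $\eps$, $T$ and $u$ be as in the proposition. By Lemma~\ref{injective}, we may regard $Y_u$ as the set of cosets contained in $G(\Oo_u)\,\alpha^\vee(\varpi)^b\,G(\Oo_u)$. The group $\Lambda=\langle\gamma,\eps\rangle$ is abelian and acts on $Y_u$. We compute the sum \eqref{cycles} one $\Lambda$-orbit at a time.

By the Cartan decomposition, the cosets that meet $T(K_u)$ are exactly the points $s(\beta^\vee(\varpi))\Omega$, $\beta\in\Phi_l$. They are distinct and fixed by $\Lambda$. Their total contribution is $\sum_\beta F_\gamma(\beta^\vee(\varpi))$.

Let $y$ be any other point, with stabiliser $\Lambda_y$. All cycles of $\gamma$ in the orbit $\Lambda y$ have the same length $k$. By \eqref{conj}, we have $\ph^{ry}(\gamma^k)=\ph^y(\gamma^k)$ for $r\in\Lambda$. So the contribution of this orbit is
$$
[\Lambda:\Lambda_y\langle\gamma\rangle]\cdot\ph^y(\gamma^k).
$$
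Take the root $\beta$ from Lemma~\ref{stabiliser}. It induces a surjection from $\Lambda/\Lambda_y\langle\gamma\rangle$ onto the quotient $\langle\beta(\gamma),\beta(\eps)\rangle/\langle\beta(\gamma)\rangle$, formed in $k_u^*$. The order of this quotient is divisible by $e$. Since $e\ph=0$, the orbit contributes zero.

This proves Proposition~\ref{Cycles}, and with it Theorems~\ref{Identity} and~\ref{main}.

\section{Solvable quotients}\label{SolvableSection}

In this section we assume (MP) and $S\cap\mathcal A=\varnothing$. Recall that $M(S,G)$ is the group of classes of topological central extensions of $G(\A)$ by $\R/\Z$ that split over $G(K)$. The next lemma is a form of the known fact that a finite congruence kernel is central, see \cite{PRsurvey}.

\begin{lem}\label{central}
For every open $C_1\le C$ that is normal in $\hat G$, the group $D=C/C_1$ is central in $\tilde G$ and is contained in $\tilde G'$.
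\end{lem}

\begin{proof}
Write $G(\A)=G_{\mathcal A}\times G^{\mathcal A}$, and let $H$ be the preimage of $G^{\mathcal A}$ in $\tilde G$. Let $O\unlhd\tilde G$ be open and of finite index. By (MP), $O$ has the same intersection with the dense subgroup $G(K)$ as the preimage of some open subgroup of $G_{\mathcal A}$. So it equals that preimage, and $O\ge H$. In particular, $H$ centralises $D$.

The group $G^{\mathcal A}$ is topologically perfect, so $H=H'D$ and $\tilde G/H'$ is profinite. Hence $H'$ is an intersection of subgroups $O$ as above, and $H'=H\ge D$. If $g\in\tilde G$ lies over $G_{\mathcal A}$, then $h\mapsto[g,h]$ is a continuous homomorphism from $H$ to the abelian group $D$. It is therefore trivial. So $g$ centralises $D$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{solvable}]
By Theorem~\ref{main}, we may apply Lemma~\ref{central} to $C_1=C''$. It shows that $C/C''$ is abelian, so $C''=C'$. Thus $\tilde G$ is a central extension of $G(\A)$ by $C^{\ab}$, split over $G(K)$. Pushing it out along characters g' embeds the dual of $C^{\ab}$ in $M(S,G)$; the map is injective because $C^{\ab}\le\tilde G'$.

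Conversely, an extension representing an element of $M(S,G)$ splits over $G(K)$ and over some compact open subgroup. On the intersection of these groups, the two splittings differ by a character, which has finite order by Margulis' theorem. Hence the first splitting is continuous in the $S$-arithmetic topology and extends to $\hat G$. Its restriction to $C$ is a character that gives the chosen extension.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary}]
(a) Let $\Gamma=G(K)\cap\Omega$, where $\Omega\le G(\A)$ is compact and open. The profinite completion of $\Gamma$ is the preimage of $\Omega$ in $\hat G$. The group $C'$ has trivial image in every prosolvable quotient. So the prosolvable completion of $\Gamma$ is a quotient of an extension of $\Omega$ by the finite group $C^{\ab}$. It remains to recall from \cite{PlRapBG} that $\Omega$ is a product of finitely many procyclic subgroups.

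(b) Here (MP) holds, and $M(S,G)$ is trivial by the main theorem of \cite{PRmeta}. So we can take $c_n=1$.

(c) The given $S$-congruence subgroup is dense in $\SL_2(K_v)$ by strong approximation. Hence it is the amalgam of $\Gamma_1$ and $\Gamma_2$ over their intersection, and the two homomorphisms extend to it. Since $\rk_SG\ge2$, the argument for (b) applies.
\end{proof}

\end{document}
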